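# Endpoint Poincaré and Bourgain–Brezis inequalities on all Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldi and Rosa proved global Poincaré inequalities for Rumin forms on the Cartan group, including the case of $L^1$ data. We prove scale-invariant graded Poincaré inequalities on every Carnot group and in every degree. They hold at both endpoints of the range of exponents, apart from the two classical exceptions, and in the whole Lorentz scale. On the Cartan group they give the optimal rearrangement-invariant target for $L^1$ data, and bounded primitives with full Sobolev regularity for critical data. They also extend the Pansu–Rumin vanishing theorem for $\ell^{q,p}$ cohomology to $p=1$ and $q=\infty$. The main tool is a new inequality for vector measures, with an elementary proof.

## 1. Introduction

Let $G$ be a Carnot group of dimension $n\ge2$ and homogeneous dimension $Q$, and let $(E_0^\bullet,d_c)$ be its Rumin complex. Forms are written in a left-invariant frame and may have distributional coefficients. The component of weight $w$ of a form $\omega$ is $\omega_w$.

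We write $X^I$ for a word of length $|I|$ in a basis of horizontal left-invariant fields, and $\nabla^jf=(X^If)_{|I|=j}$. The space of finite measures is $\mathcal M$, with norm $\|\mu\|$. The norm of the Lorentz space $L^{p,r}$ is $\|\cdot\|_{p,r}$.

Fix a degree $1\le h\le n$. Let $a_-\le a_+$ be the extreme weights of $E_0^{h-1}$, let $b_-\le b_+$ be those of $E_0^h$, and put $D=b_+-a_-$. We shall see that $a_-<b_-$, $a_+<b_+$ and $D<Q$. Call the degree *pure* if $a_-=a_+$ and $b_-=b_+$. In that case $d_c$ has order $D$.

All degrees are pure on abelian groups, on Heisenberg groups and on the Cartan group. On the Cartan group, $Q=10$ and $D=1,3,2,3,1$ for $h=1,\dots,5$.

### Previously known results

* **Cartan group.** Baldi and Rosa [BR] proved that a closed $L^p$ form has a primitive in $L^q$, where $1/q=1/p-D/Q$. This holds for $1<p<Q/D$, and for $p=1$ when $h\le4$. They suggest that graded Lebesgue norms should give the corresponding statement on general Carnot groups.
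* **Heisenberg groups.** The $L^1$ inequality with Lebesgue target is due to Baldi–Franchi–Pansu [BFP1] and Pansu–Tripaldi [PT]. Bounded and continuous primitives are obtained in [BFP2, BFP3].
* **General Carnot groups.** Pansu and Rumin [PR] proved graded Sobolev estimates for $1<p<\infty$. They deduced that $\ell^{q,p}H^h(G)=0$ if $1<p,q<\infty$ and $1/p-1/q\ge D/Q$. Degree $1$ is classical, and degree $n$ is treated in [BFP4]. Chanillo–Van Schaftingen [CV] and Van Schaftingen–Yung [VY] proved $L^1$ estimates under sufficient cancellation conditions. Wang and Yung [WY] proved a subelliptic Bourgain–Brezis approximation lemma.
* **Euclidean space.** The endpoint theory starts with Bourgain and Brezis [BB]. Optimal Lorentz estimates are due to Hernandez–Spector [HS], Stolyarov [S1] and Hernandez–Raiţă–Spector [HRS]. Anisotropic dilations are treated in [S2]. For recent results on bounded primitives in critical smoothness spaces, see [A1, A2, DD].

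### New results

Let $1\le p\le Q/D$. For integers $a_-\le t\le b_+$ define $p_t\in[1,\infty]$ by
$$\frac1{p_t}=\frac1p-\frac{b_+-t}{Q}.$$
Choose $r_t\in[1,\infty]$, nonincreasing in $t$. For example, $r_t=p_t$ gives Lebesgue spaces, and $r_t$ may also be constant. Set
$$Y_t=L^{p_t,r_t}\ \text{ if }1<p_t<\infty,\qquad Y_t=\mathcal M\ \text{ if }p_t=1,\qquad Y_t=L^\infty\ \text{ if }p_t=\infty .$$
Choose an integer $m$ with $a_+\le m\le b_+$, and with $m<b_+$ if $p=1$. For forms of degree $h-1$ or $h$, put
$$\|\omega\|_{(m)}=\sum_w\ \sum_{j=0}^{\max(m-w,0)}\|\nabla^j\omega_w\|_{Y_{w+j}} .$$
All terms scale in the same way under dilations.

**Theorem 1.** *Assume $(h,p)\ne(n,1)$ and $(h,p)\ne(1,Q)$. Every $d_c$-closed $h$-form $\alpha$ with $\|\alpha\|_{(m)}<\infty$ has a primitive $\phi$ satisfying*
$$d_c\phi=\alpha,\qquad \|\phi\|_{(m)}\le C\|\alpha\|_{(m)},$$
*with $C$ independent of $\alpha$. In particular, if $a_+\le b_-$, the choice $m=a_+$ gives*
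$$\sum_v\|\phi_v\|_{Y_v}\le C\sum_w\|\alpha_w\|_{Y_w}.\tag{1}$$

The new content lies at the endpoints $p=1$ and $p=Q/D$; the interior range is close to [PR]. In the Lebesgue scale, the inequality fails in both excluded cases (§6).

The condition $a_+<b_-$ holds in every pure degree. It also holds on every Carnot group for $h=1,2,n-1,n$, because $E_0^0,E_0^1,E_0^{n-1},E_0^n$ each have a single weight.

When $a_+>b_-$, the norm of $\alpha$ involves derivatives of its low-weight components. Their integrability is necessary for $\|\phi\|_{(m)}<\infty$. We do not decide whether (1) itself holds in that case.

Taking $m=b_+-1$ and $m=b_+$ at the two endpoints gives the following.

**Corollary 2.** *Let $\alpha$ be a closed form of pure degree $h$.*

*(i) If $h<n$ and $\alpha\in\mathcal M$, there is a primitive with*
$$\sum_{j=0}^{D-1}\|\nabla^j\phi\|_{Q/(Q-D+j),\,1}\le C\|\alpha\| .$$

*(ii) If $h>1$, $1\le r\le\infty$ and $\alpha\in L^{Q/D,r}$, there is a primitive with*
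$$\|\phi\|_\infty+\|\nabla^D\phi\|_{Q/D,\,r}\le C\|\alpha\|_{Q/D,\,r}.$$

On the Cartan group, (i) replaces the target $L^{Q/(Q-D)}$ of [BR] by the strictly smaller space $L^{Q/(Q-D),1}$. This is the smallest possible rearrangement-invariant target (§6). Part (ii) gives the opposite endpoint, even for weak-type data.

One can also measure all components in $L^1$.

**Theorem 3.** *Let $h<n$ and $a_+<b_-$. Every closed $h$-form $\alpha\in\mathcal M$ has a primitive $\phi^-+\phi^+$ with*
$$\sum_v\|\phi_v^\pm\|_{Q/(Q-b_\pm+v),\,1}\le C\|\alpha\|.$$

**Corollary 4.** *On every Carnot group, $\ell^{q,p}H^h(G)=0$ whenever $1\le p\le q\le\infty$, $1/p-1/q\ge D/Q$ and $(h,p)\notin\{(n,1),(1,Q)\}$.*

In pure degrees the threshold $D/Q$ is sharp, by [PR, Theorem 1.1(ii)].

These results rest on Theorem 6 below. That theorem also extends the Lorentz inequality of [S1], and the strong Bourgain–Brezis inequality, to all Carnot groups (Corollary 7).

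## 2. Preliminaries

We write $\lambda x$ for dilations and $|x|$ for the Carnot–Carathéodory distance from $x$ to the identity $e$. Put $B(x,R)=\{z:|x^{-1}z|<R\}$, and let $M$ be the uncentred maximal operator. The degree of a polynomial is its homogeneous degree. "Test" means smooth and compactly supported.

For $k\in\mathbb Z$ and a scalar or matrix function $\psi$, put
$$A_k^\psi f(x)=\int\psi(y)f(x\cdot2^ky)\,dy=2^{-kQ}\int\psi\big(2^{-k}(x^{-1}z)\big)f(z)\,dz .$$
This extends to measures and, for test $\psi$, to distributions. The operators $A_0^\psi$ with test kernels are stable under transposition, and under composition on either side with left-invariant differential operators.

Let $\rho(y)=(1+|y|)^{-Q-1}$ and $P_k=A_k^\rho$. We use the following standard facts [FS, St, BS]. Here $0<s<Q$, $1<p<\infty$ and $1\le r\le\infty$.

**(F1)** The operator $P_k$ is symmetric, and $P_k|g|\le CMg$. For a positive measure $\lambda$, we have $P_k\lambda(x)\le CP_k\lambda(x')$ whenever $|x^{-1}x'|\le2^k$, and
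$$2^{ks}\|P_k\lambda\|_{Q/(Q-s),\,1}\le C\|\lambda\|.$$

**(F2)** The kernel of $\sum_k2^{ks}P_k$ is at most $C|x^{-1}z|^{s-Q}$. Hence this operator maps $L^{p,r}$ to $L^{\tilde p,r}$ when $1/\tilde p=1/p-s/Q>0$.

**(F3)** $M$ is bounded on $L^{p,r}$. If $\psi$ is a test function with integral zero, the sums $\sum_{k\in\Lambda}A_k^\psi$ over finite intervals $\Lambda$ are uniformly bounded on $L^{p,r}$.

We also need a compactly supported version of a familiar moment lemma.

**Lemma 5.** *If a test function $\psi$ annihilates the polynomials of degree at most $N$, there are test functions $\psi_I$ with integral zero such that*
$$A_k^\psi f=2^{kN}\sum_{|I|=N}A_k^{\psi_I}X^If\qquad\text{for all }k\text{ and }f.$$

*Proof.* Let $V_j$ be the span of the functions $X^I\varphi$ with $|I|=j$ and $\varphi\in C_c^\infty$. A test function with integral zero is the divergence of a test vector field. Expand this field in a left-invariant frame. The members of the frame are divergence-free and are combinations of nonempty words, so the function lies in $V_1$.

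Thus $C_c^\infty=V_1+\mathbb R\chi$, where $\int\chi=1$. By iteration,
$$C_c^\infty=V_{N+1}+\operatorname{span}\{X^I\chi:|I|\le N\}.$$
By the Poincaré–Birkhoff–Witt theorem, the codimension of $V_{N+1}$ is at most the dimension of the space of polynomials of degree at most $N$. Since $V_{N+1}$ annihilates these polynomials, it equals their annihilator.

Hence $\psi=\sum_{|I|=N}(X^I)^*\psi_I$ with $\psi_I\in V_1$. Integration by parts gives the formula. ∎

## 3. An inequality for vector measures

Give $\mathbb R^l$ the $\ell^1$ norm. Let $\mathcal T$ be the set of real functions $\psi$ such that
$$|\psi|\le\rho,\qquad |\psi(y)-\psi(z)|\le|y^{-1}z|\,\rho(y)\quad\text{whenever }|y^{-1}z|\le2 .$$
Every Schwartz function is a multiple of a member of $\mathcal T$. Put
$$N_k\mu=\sup_{\psi\in\mathcal T}|A_k^\psi\mu|\le P_k|\mu| .$$

**Theorem 6.** *Let $0<s<Q$, $q=Q/(Q-s)$ and $1\le r\le\infty$. Let $\Phi$ be a Schwartz $l\times l$ matrix function with $\Phi(e)=\mathrm{Id}$. For every finite $\mathbb R^l$-valued measure $\mu$ and every interval $\Lambda\subset\mathbb Z$,*
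$$\Big\|\sum_{k\in\Lambda}2^{ks}N_k\mu\Big\|_{q,r}\le C\|\mu\|+C\Big\|\sup_{k\in\Lambda}2^{ks}|A_k^\Phi\mu|\Big\|_{q,r}.\tag{2}$$
*The constant is independent of $\mu$ and $\Lambda$.*

The idea of telescoping the mass lost to cancellation, and gaining from the exclusion of Dirac masses, comes from [ASW, S1]. Here the cancellation is removed by a matching procedure. Step 2 is a variant of the Muckenhoupt–Wheeden inequality [MW], proved by the usual Carleson embedding argument.

*Proof.* By monotone convergence we may assume that $\Lambda=\{k_0,\dots,k_1\}$ is finite. Sums and suprema over scales are taken in $\Lambda$.

**Step 1: matching opposite charges.** First let $l=1$, and start from the Jordan decomposition $\mu_{k_0-1}^\pm=\mu^\pm$. Given $\mu_{k-1}^\pm$, consider the positive measures on
$$\{(y,z):|y^{-1}z|\le2^{k+1}\}$$
whose first and second marginals are at most $\mu_{k-1}^+$ and $\mu_{k-1}^-$ respectively. They form a bounded, tight, weakly closed set. So one of them, $\gamma_k$, has maximal mass. Let $\gamma_k^\pm$ be its marginals, and set
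$$\mu_k^\pm=\mu_{k-1}^\pm-\gamma_k^\pm,\qquad \mu_k=\mu_k^+-\mu_k^-,\qquad \nu_k=\mu_k^++\mu_k^-.$$

No ball of radius $2^k$ is charged by both $\mu_k^+$ and $\mu_k^-$. Otherwise we could add to $\gamma_k$ a small multiple of the product of their restrictions to that ball. Moreover,
$$\mu-\mu_k=\sum_{j\le k}\int(\delta_y-\delta_z)\,d\gamma_j(y,z),\qquad \sum_j\|\gamma_j\|\le\|\mu\|.$$
The definition of $\mathcal T$ therefore gives
$$\varepsilon_k:=N_k(\mu-\mu_k)\le\sum_{j\le k}2^{j+1-k}P_k\gamma_j^+ .$$

For general $l$, do this in each coordinate and let $\nu_k$ be the sum of the resulting positive measures. Using (F1), we obtain:

* **(a)** $|\mu_k|\le\nu_k\le|\mu|$, and $\nu_k$ decreases as $k$ increases.
* **(b)** $|A_k^\chi\mu_k|=A_k^\chi\nu_k$ for every bounded Borel $\chi\ge0$ vanishing outside $B(e,1)$.
* **(c)** $\sum_k2^{ks}\|\varepsilon_k\|_{q,1}\le C\|\mu\|$.

Put $u_k=2^{ks}P_k\nu_k$ and $\varphi_k=2^{ks}|A_k^\Phi\mu|$. Then
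$$2^{ks}N_k\mu\le u_k+2^{ks}\varepsilon_k.\tag{3}$$

**Step 2: from the supremum to the sum.** We claim that
$$\Big\|\sum_ku_k\Big\|_{q,r}\le C\Big\|\sup_ku_k\Big\|_{q,r}+C\|\mu\|.\tag{4}$$
For $i<k_1$ let $\lambda_i=\nu_i-\nu_{i+1}\ge0$, and put
$$F=\sup_ku_k+\sum_{i<k_1}2^{is}P_i\lambda_i.$$
Since $\sum\|\lambda_i\|\le\|\mu\|$, (F1) bounds $\|F\|_{q,r}$ by the right side of (4).

Let $B$ be a ball of radius $2^k$, with $k\in\Lambda$. For $i\le k$ and any positive measure $\lambda$, we have $\lambda(2B)\le C\int_{3B}P_i\lambda$. Writing $\nu_j=\nu_k+\sum_{j\le i<k}\lambda_i$, we get
$$\sum_{j\le k}2^{js}\nu_j(2B)\le C2^{ks}\nu_k(2B)+C\sum_{i<k}2^{is}\lambda_i(2B)\le C\int_{3B}F\le C\int_BMF.\tag{5}$$

Let $g\ge0$ and $\tau>0$. Consider the balls $B(y,2^j)$ with $j\in\Lambda$ and $P_jg(y)>\tau$. By (F1), they lie in $\{Mg>c\tau\}$. Select a maximal disjoint subfamily, taking larger radii first. Each ball of the family then meets a selected ball $B$ of at least its own radius, so its centre lies in $2B$. Summing (5) over the selected balls gives
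$$\sum_j2^{js}\nu_j\{P_jg>\tau\}\le C\int_{\{Mg>c\tau\}}MF .$$
Integrating in $\tau$ yields
$$\int g\sum_ju_j=\sum_j2^{js}\int P_jg\,d\nu_j\le C\int Mg\,MF\le C\|g\|_{q',r'}\|F\|_{q,r}.$$
This proves (4) by duality.

**Step 3: a contraction across scales.** We claim that, for some $q_0\in(1,q)$ independent of $\mu$ and $\Lambda$,
$$\Big\|\sup_ku_k\Big\|_{q,r}\le C\Big\|\Big(\sum_k\varphi_k^{q_0}\Big)^{1/q_0}\Big\|_{q,r}+C\|\mu\|.\tag{6}$$
Let $J$ be a large integer and let $L=2J$. Until $J$ is fixed, only constants marked $C_J$ depend on it. Define
$$\Theta(y)=\frac1J\sum_{j=0}^{J-1}\Phi(2^jy),\qquad \chi(y)=\frac1J\sum_{j=0}^{J-1}\mathbf 1_{\{2^j|y|<1\}}.$$
Because $\Phi(e)=\mathrm{Id}$,
$$|\Phi(y)-\mathbf 1_{\{|y|<1\}}\mathrm{Id}|\le C\min(|y|,|y|^{-Q-1}).$$
Summing over dyadic dilates gives $|\Theta-\chi\,\mathrm{Id}|\le C\rho/J$. By (a) and (b),
$$A_k^\chi\nu_k=|A_k^\chi\mu_k|\le\frac CJP_k\nu_k+\mathcal E_k,\qquad \mathcal E_k:=|A_k^\Theta\mu|+C_J\varepsilon_k .$$

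Also $\rho(2^Ly)\le\chi(y)+2^{1-J}\rho(y)$, as one sees by treating $|y|<2^{-J}$ and $|y|\ge2^{-J}$ separately. Hence
$$2^{-LQ}P_{k-L}\nu_k\le\frac{C_0}JP_k\nu_k+\mathcal E_k .$$
Define
$$\theta_k=\min\Big\{\frac{C_0}J,\ \frac{2^{-LQ}P_{k-L}\nu_k}{P_k\nu_k}\Big\},$$
with $\theta_k=0$ if $\nu_k=0$. Then
$$2^{-LQ}P_{k-L}\nu_k\le\theta_kP_k\nu_k+\mathcal E_k.\tag{7}$$

Let $\mathrm{Av}_kf(x)$ be the average of $f$ over $B(x,2^k)$. The kernel of $\mathrm{Av}_kP_{k-L}$ is at most $C$ times that of $P_k$. At distances up to $2^{k+1}$ this follows from $\int\rho<\infty$, and at larger distances from the decay of $\rho$. Together with (F1), this gives
$$\mathrm{Av}_k\theta_k\le C_22^{-LQ},\qquad u_k\le C_1\mathrm{Av}_ku_k.\tag{8}$$

Keeping $\mu$ fixed, define a positive linear operator $T$ on sequences of functions indexed by $\Lambda$:
$$(Tf)_{k-L}=C_12^{LQ/q}\,\theta_k\,\mathrm{Av}_kf_k\qquad(k,\ k-L\in\Lambda),$$
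and $(Tf)_j=0$ for $j>k_1-L$. Since $Q-s=Q/q$, (7) and (8) imply $u\le Tu+v$. Here
$$v_{k-L}=2^{LQ/q}2^{ks}\mathcal E_k+2^{(k-L)s}P_{k-L}(\nu_{k-L}-\nu_k),$$
and $v_j=u_j$ for $j>k_1-L$.

We have $A_k^\Theta=J^{-1}\sum_{j=0}^{J-1}2^{-jQ}A_{k-j}^\Phi$ and $\sum_k\|\nu_{k-L}-\nu_k\|\le L\|\mu\|$. So (c) and (F1) give, for every $t\ge1$,
$$\Big\|\Big(\sum_kv_k^t\Big)^{1/t}\Big\|_{q,r}\le C_J\Big\|\Big(\sum_k\varphi_k^t\Big)^{1/t}\Big\|_{q,r}+C_J\|\mu\|.\tag{9}$$

By Jensen's inequality, the symmetry of $\mathrm{Av}_k$, and (8),
$$\int\theta_k^t|\mathrm{Av}_kf|^t\le\int|f|^t\,\mathrm{Av}_k(\theta_k^t)\le(C_0/J)^{t-1}C_22^{-LQ}\int|f|^t .$$
Therefore
$$\|T\|_{L^t(\ell^t)\to L^t(\ell^t)}\le C_1C_2^{1/t}(C_0/J)^{1-1/t}\,2^{LQ(1/q-1/t)}.$$
Fix $J$ so that the right side is at most $1/4$ for $t=q$. By continuity, it is at most $1/2$ for two exponents $1<q_0<q<q_1<\infty$.

The operator $T$ is positive and nilpotent, so $u\le Sv$ with $S=\sum_{i\ge0}T^i$. For $j=0,1$, the operator $S$ has norm at most $2$ on $L^{q_j}(\ell^{q_j})$, and hence from $L^{q_j}(\ell^{q_0})$ to $L^{q_j}(\ell^\infty)$. By real interpolation it maps $L^{q,r}(\ell^{q_0})$ to $L^{q,r}(\ell^\infty)$, with a uniform bound. Now (9) proves (6).

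**Step 4: absorption.** Let $\mathcal N$ be the left side of (2). It is finite because $\Lambda$ is finite. For every $\eta>0$,
$$\Big(\sum\varphi_k^{q_0}\Big)^{1/q_0}\le\Big(\sum\varphi_k\Big)^{1/q_0}\big(\sup\varphi_k\big)^{1-1/q_0}\le\eta\sum\varphi_k+C_\eta\sup\varphi_k .$$
Also $\varphi_k\le C2^{ks}N_k\mu$. Thus (3), (c), (4) and (6) give
$$\mathcal N\le C\eta\,\mathcal N+C_\eta\|\sup\varphi_k\|_{q,r}+C\|\mu\|.$$
Choosing $\eta$ small completes the proof. ∎

**Corollary 7.** *Let $s,q,r$ be as above. Let $K$ be smooth away from $e$ and homogeneous of degree $s-Q$.*

*(i) Let $W\subset\mathcal S'(G;\mathbb R^l)$ be a closed subspace, invariant under left translations and dilations, that contains no $\xi\delta_e$ with $\xi\ne0$. Then*
$$\|\mu*K\|_{q,1}\le C\|\mu\|\qquad(\mu\in W\cap\mathcal M).$$

*(ii) Let $s$ be an integer. Let $\mathcal L$ be a homogeneous left-invariant differential operator of order $\kappa$ such that $\mathcal L(\xi\delta_e)\ne0$ for all $\xi\ne0$. If $\mu\in\mathcal M$ and $\mathcal L\mu=\sum_{|I|=\kappa+s}X^Ig_I$, then*
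$$\|\mu*K\|_{q,r}\le C\|\mu\|+C\sum_I\|g_I\|_{q,r}.$$

*Proof.* A dyadic decomposition of $K$ gives $|\mu*K|\le C\sum_k2^{ks}N_k\mu$ almost everywhere.

(i) The values at $e$ of the Schwartz functions annihilating $W$ fill $\mathbb R^l$. Indeed, a vector $\xi$ orthogonal to all of them satisfies $\xi\delta_e\in W$, by Hahn–Banach. Choose $\Phi$ with $\Phi(e)=\mathrm{Id}$ and with rows annihilating $W$. Then $A_k^\Phi\mu=0$, and (2) applies.

(ii) In the same way, choose the rows of $\Phi$ of the form $\mathcal L^*\eta$ with $\eta$ test. Integration by parts gives $2^{ks}|A_k^\Phi\mu|\le C\sum_IMg_I$. Apply (2) and (F3). ∎

## 4. Test forms and a homotopy

We use the following properties of Rumin's complex; see [Ru], [PR, §4] and [BFTT].

* There are left-invariant differential operators $\sigma:E_0^\bullet\to\Omega^\bullet$, $\pi:\Omega^\bullet\to E_0^\bullet$ and $U:\Omega^\bullet\to\Omega^{\bullet-1}$, commuting with dilations, such that
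$$d\sigma=\sigma d_c,\qquad d_c\pi=\pi d,\qquad\pi\sigma=1,\qquad\sigma\pi=1-dU-Ud .$$
In the usual notation, $\sigma=\Pi_E$ and $\pi=\Pi_{E_0}\Pi_E$.
* The block of $d_c$ from weight $w$ to weight $u$ is homogeneous of order $u-w$, and vanishes unless $u>w$.
* The Hodge star maps $E_0^j$ onto $E_0^{n-j}$, and $d_c^*=\pm\star d_c\star$.

**Lemma 8.** *Let $\xi$ be an element of the fibre of $E_0^j$. If $j\ge1$, then $\xi=(d_c\eta)(e)$ for a test form $\eta$. If $j\le n-1$, then $\xi=(d_c^*\eta)(e)$ for a test form $\eta$.*

*Proof.* The constant form $\xi$ is $d_c$-closed. For $j\ge1$, the Poincaré lemma gives $\sigma\xi=d\zeta$, so $\xi=d_c\pi\zeta$. Multiply $\pi\zeta$ by a cutoff equal to $1$ near $e$. The second assertion follows by applying $\star$. ∎

Primitives of constant forms were used in a similar way in [PT].

Since $d_c$ strictly raises weights, Lemma 8 gives $a_-<b_-$ and $a_+<b_+$. Also $D<Q$, because $b_+=Q$ requires $h=n$, while $a_-=0$ requires $h=1$.

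**Lemma 9.** *Let $h<n$, and let $b$ be a weight of $E_0^h$. There are matrix test functions $\Phi$ and $\beta_w$ such that every closed $h$-form $\alpha$ satisfies*
$$A_k^\Phi\alpha_b=-\sum_{w\ne b}2^{k(w-b)}A_k^{\beta_w}\alpha_w\qquad(k\in\mathbb Z).\tag{10}$$
*Moreover, $\Phi(e)=\mathrm{Id}$, and $\beta_w$ annihilates the polynomials of degree at most $b-w$.*

*Proof.* For each $\xi$ in an orthonormal basis of the weight-$b$ fibre, take $\beta^\xi=d_c^*\eta^\xi$ with $\beta^\xi(e)=\xi$. Delete from $\eta^\xi$ its components of weight at most $b$. This leaves $\beta_b^\xi$ unchanged. Each $\beta_w^\xi$ is now a sum of derivatives of test functions of order greater than $b-w$, so it has the required moments.

The pullback of $\alpha$ under $y\mapsto x\cdot2^ky$ is closed, and hence orthogonal to $\beta^\xi$. Its components are $2^{kw}\alpha_w(x\cdot2^ky)$. This gives (10), where the rows of $\Phi$ and $\beta_w$ are $\beta_b^\xi$ and $\beta_w^\xi$. ∎

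The next construction averages Cartan's formula, as in de Rham's regularization.

**Lemma 10.** *There are operators $S_k$ and $H_k$ on Rumin forms, of degrees $0$ and $-1$, such that*
$$S_k-S_{k+1}=d_cH_k+H_kd_c,\qquad S_k\alpha\to\alpha\ \text{ in }\mathcal D'\text{ as }k\to-\infty.$$
*The block of $S_k$ from weight $w$ to weight $u$ has the form $2^{k(w-u)}A_k^\psi$. For each weight $v$ and word $I$, with $t=v+|I|$,*
$$X^I(H_k\alpha)_v=\sum_w2^{k(w-t)}A_k^{\psi_w}\alpha_w.\tag{11}$$
*All kernels are test functions independent of $k$, and $\psi_w$ annihilates the polynomials of degree at most $t-w$.*

*Proof.* Let $R_g(x)=xg$, and fix a test function $\chi$ with $\int\chi=1$. Let $Z(\tau,g)$ be the left-invariant field that equals $\frac{d}{d\tau}(\tau g)$ at the point $\tau g$. It depends polynomially on $(\tau,g)$. Cartan's formula gives
$$\frac d{d\tau}R_{\tau g}^*=R_{\tau g}^*\big(d\,i_{Z(\tau,g)}+i_{Z(\tau,g)}\,d\big).$$
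On ordinary forms, define
$$\tilde S_k=\int\chi(g)R_{2^kg}^*\,dg,\qquad T_{\tau_0,\tau_1}=-\int_{\tau_0}^{\tau_1}\!\!\int\chi(g)R_{\tau g}^*\,i_{Z(\tau,g)}\,dg\,d\tau .$$
Then
$$\tilde S_0-\tilde S_1=dT_{1,2}+T_{1,2}d,\qquad1-\tilde S_0=dT_{0,1}+T_{0,1}d.\tag{12}$$
The change of variables $y=\tau g$ shows that $\tilde S_0$ and $T_{1,2}$ have the form $A_0^\psi$ with test kernels.

Let $\Delta_k$ be pullback by $x\mapsto2^kx$, so that $\tilde S_k=\Delta_k^{-1}\tilde S_0\Delta_k$. Set
$$S_k=\pi\tilde S_k\sigma,\qquad H_k=\Delta_k^{-1}\pi T_{1,2}\sigma\Delta_k.$$
All assertions except the one about moments follow from (12) and scaling.

Let $\mathcal P_N$ be the space of polynomial forms with $\deg\omega_w\le N-w$ for all $w$. The operators $\sigma$ and $\pi$ preserve $\mathcal P_N$, by homogeneity. So does $R_g^*$: right translation does not increase polynomial degrees, and the transpose of $\mathrm{Ad}_{g^{-1}}$ does not increase weights. Contraction with a left-invariant field maps $\mathcal P_N$ into $\mathcal P_{N-1}$.

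Hence $H_0\mathcal P_t\subset\mathcal P_{t-1}$. For $\alpha\in\mathcal P_t$, the polynomial $(H_0\alpha)_v$ therefore has degree less than $|I|$, and $X^I(H_0\alpha)_v=0$. This is the moment condition. ∎

## 5. Proof of Theorem 1

Normalize $\|\alpha\|_{(m)}=1$, and put
$$\phi^N=\sum_{-N\le k<N}H_k\alpha,\qquad\text{so that}\qquad d_c\phi^N=S_{-N}\alpha-S_N\alpha .$$
By Hölder's inequality,
$$\|(S_N\alpha)_u\|_\infty\le C\sum_w2^{N(w-u-Q/p_w)}\le C2^{-NQ/p_u}.$$
Here $p_u<\infty$, because $u\ge b_->a_-$. Thus $d_c\phi^N\to\alpha$ in $\mathcal D'$.

It suffices to bound $\|\phi^N\|_{(m)}$ uniformly in $N$, possibly after subtracting a closed form. A subsequence then converges weakly to a primitive, and lower semicontinuity gives the estimate.

The terms to be bounded are $\|X^I\phi_v^N\|_{Y_t}$ with $t=v+|I|\le m$. Our choice of $m$ ensures that $p_t>1$. In Steps 1 and 2 we assume $p_t<\infty$ and estimate the contribution of each $\alpha_w$ to (11).

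**Step 1: components with $p_w>1$.** If $w>t$, the contribution is at most
$$C\sum_k2^{k(w-t)}P_k|\alpha_w|.$$
By (F2), this is bounded in $L^{p_t,r_w}\subset Y_t$.

If $w\le t$, Lemmas 5 and 10 express the contribution as
$$\sum_{|I'|=t-w}\ \sum_{-N\le k<N}A_k^{\psi_{I'}}X^{I'}\alpha_w,\qquad\int\psi_{I'}=0 .$$
By (F3), its norm in $Y_t$ is at most $C\|\nabla^{t-w}\alpha_w\|_{Y_t}\le C$. This proves the theorem for $1<p<Q/D$.

**Step 2: the endpoint $p=1$.** Now $h<n$ and every $p_t$ is finite. Only the contribution of the measure $\mu=\alpha_b$, with $b=b_+$, remains.

Put $s=b-t$. Then $0<s<Q$ and $p_t=Q/(Q-s)$. The contribution is at most $C\sum_k2^{ks}N_k\mu$.

Take $\Phi$ from Lemma 9. Multiply (10) by $2^{ks}$, and apply Lemma 5 to the terms with $w\le t$. This gives
$$\sup_k2^{ks}|A_k^\Phi\mu|\le C\sum_{t<w<b}\ \sum_k2^{k(w-t)}P_k|\alpha_w|+C\sum_{w\le t}M(\nabla^{t-w}\alpha_w).$$
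The right side is bounded in $Y_t$, by (F2) and (F3). Theorem 6 now gives the required estimate.

**Step 3: the endpoint $p=Q/D$.** Now $h\ge2$ and $p>1$. Write $a=a_-$. We may assume $m>a$: if $m=a$, replacing $m$ by $a+1\le b_-$ leaves the norm of $\alpha$ unchanged and strengthens the conclusion.

Step 1 controls every term except the supremum norm of $f=\phi_a^N$. Put $s=m-a$ and $q=Q/(Q-s)$. Then $Y_m=L^{q',r_m}$, and Step 1 gives $\|\nabla^sf\|_{Y_m}\le C$.

*Reduction to finitely many scales.* Choose a test function $\chi$ with $\int\chi P=P(e)$ for all polynomials $P$ of degree at most $s$. The function $f$ is a finite sum of terms $A_k^\psi\alpha_w$. So $\nabla f$ is bounded, and $f\in\sum_wL^{p_w,\infty}$ with $1<p_w<\infty$. Consequently
$$f_K:=A_{-K}^\chi f-A_K^\chi f\longrightarrow f\quad\text{uniformly as }K\to\infty .$$
Fix $K$ with $\|f-f_K\|_\infty\le1$, and let $\Lambda=\{-K,\dots,K-1\}$. Lemma 5, applied to $A_k^\chi-A_{k+1}^\chi$, gives
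$$f_K=\sum_{k\in\Lambda}2^{ks}\sum_{|I|=s}A_k^{\psi_I}X^If.\tag{13}$$

*Closed building blocks.* Let $\xi$ run over an orthonormal basis of the weight-$a$ fibre of $E_0^{h-1}$. Since $h-1\ge1$, Lemma 8 gives closed test forms $\gamma^\xi$ with $\gamma^\xi(e)=\xi$. Let $\Phi$ have rows $\gamma_a^\xi$, so that $\Phi(e)=\mathrm{Id}$. Define forms $\gamma_{x,k}^\xi$ by
$$(\gamma_{x,k}^\xi)_v(z)=2^{k(a-v-Q)}\,\gamma_v^\xi\big(2^{-k}(x^{-1}z)\big).$$
Each is a multiple of a pullback of $\gamma^\xi$ by a translation and a dilation, so it is closed. For $\mu\in L^1$ with values in the weight-$a$ fibre, the $\xi$-coordinate of $A_k^\Phi\mu(x)$ is $\langle\mu,(\gamma_{x,k}^\xi)_a\rangle$.

*Duality.* For such $\mu$, (13) and Theorem 6 give
$$|\langle f_K,\mu\rangle|\le C\int|\nabla^sf|\sum_{k\in\Lambda}2^{ks}N_k\mu\le C\|\mu\|_1+C\Big\|\sup_{k\in\Lambda}2^{ks}|A_k^\Phi\mu|\Big\|_{q,r_m'}.$$
Let $V$ be the closure of $L^{q,1}$ in $L^{q,r_m'}$. Its dual is $Y_m$, including when $r_m=1$. Apply Hahn–Banach to the image of
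$$\mu\longmapsto\big(\mu,(2^{ks}A_k^\Phi\mu)_{k\in\Lambda}\big)\in L^1\oplus V(\ell^\infty).$$
We obtain $f_\infty\in L^\infty$ and functions $g_k^\xi$ such that
$$f_K=f_\infty+\Gamma_a,\qquad\Gamma=\sum_{k\in\Lambda}\sum_\xi2^{ks}\int g_k^\xi(x)\,\gamma_{x,k}^\xi\,dx .$$
With $g=\sum_{k,\xi}|g_k^\xi|$, they satisfy $\|f_\infty\|_\infty+\|g\|_{Y_m}\le C$. The constant is independent of $N$ and $K$.

*The corrected primitive.* The form $\Gamma$ is smooth and closed, and $\|(\phi^N-\Gamma)_a\|_\infty\le C$. For $a<t=v+j\le m$,
$$|\nabla^j\Gamma_v|\le C\sum_{k,\xi}2^{k(m-t)}P_k|g_k^\xi| .$$
If $t<m$, this is bounded in $Y_t$ by (F2), since $|g_k^\xi|\le g$. If $t=m$, it is bounded in $Y_m$ by duality and (F3), because for $\zeta\ge0$,
$$\int\zeta\sum_{k,\xi}P_k|g_k^\xi|\le C\int g\,M\zeta .$$
Hence $\|\phi^N-\Gamma\|_{(m)}\le C$. This completes the proof. ∎

## 6. Further proofs and sharpness

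**Proof of Theorem 3.** Set $\phi^+=\sum_{k\ge0}H_k\alpha$ and $\phi^-=\sum_{k<0}H_k\alpha$. Fix a sign and a weight $v$. Let $\Lambda$ be the corresponding half-line, and put $b=b_\pm$, $s=b-v\in(0,Q)$ and $q=Q/(Q-s)$.

For $w\ne b$, (F1) gives
$$\sum_{k\in\Lambda}2^{k(w-v)}\|P_k|\alpha_w|\|_{q,1}\le C\|\alpha\|\sum_{k\in\Lambda}2^{k(w-b)}\le C\|\alpha\| .$$
This controls the contributions of these components to $\phi_v^\pm$. By (10), it also controls $\sup_{k\in\Lambda}2^{ks}|A_k^\Phi\alpha_b|$ in $L^{q,1}$. Theorem 6 then controls the contribution of $\alpha_b$.

In particular, both series converge absolutely in $L^1_{\rm loc}$. Finally, $\|S_N\alpha\|_\infty\le C2^{N(b_+-b_--Q)}\|\alpha\|\to0$. Hence $d_c(\phi^-+\phi^+)=\alpha$. ∎

**Proof of Corollary 4.** Give $G$ a left-invariant Riemannian metric. We use [PR, Theorem 3.3], which holds for all $1\le p\le q\le\infty$. For all sufficiently large $N$ and $N'$, it identifies $\ell^{q,p}H^h(G)$ with the closed forms in the Riemannian space $W^{N,p}$, modulo those having a primitive in $W^{N',q}$.

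Fix $N'$, take $N$ much larger, and let $\omega\in W^{N,p}$ be closed. By Sobolev embedding, all derivatives of $\omega$ needed below lie in $L^p\cap L^\infty$.

Apply Theorem 1 to $\pi\omega$, with $r_t=p_t$ and $m=a_+$. We obtain $d_c\phi=\pi\omega$, where $\phi_v\in L^{p_v}$ and $p_v\le q$. Thus $\omega=d(\sigma\phi+U\omega)$. By (12),
$$\omega=d\big(\tilde S_0\sigma\phi+\tilde S_0U\omega+T_{0,1}\omega\big).$$
The operators $\tilde S_0\sigma$ and $\tilde S_0U$ have test kernels. So the first two terms lie in $W^{N',q}$, by Young's inequality. The third does too, because right translations by elements of a compact set are uniformly bounded on $W^{N',q}$. ∎

**Optimality of the target in Corollary 2(i).** Put $q=Q/(Q-D)$. Let $Y$ be a rearrangement-invariant Banach function space such that every closed test form has a primitive with $\|\phi\|_Y\le C\|\alpha\|_1$.

Fix a nonzero closed test form $\alpha$. Dilating coefficients, let $\beta_R(x)=\alpha(R^{-1}x)$ and $\alpha_R=R^{-Q}\beta_R$. Then $\alpha_R$ is closed and $\|\alpha_R\|_1=\|\alpha\|_1$. Any primitive $\phi$ of $\alpha_R$ satisfies
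$$\|\alpha\|_2^2=\langle\phi,d_c^*\beta_R\rangle\le CR^{-D}\int_B|\phi|,\qquad B=B(e,CR).$$
Since $\|\mathbf 1_B\|_Y\,|B|^{-1}\int_B|\phi|\le\|\phi\|_Y$, we get $\|\mathbf 1_B\|_Y\le C|B|^{1/q}$. By rearrangement invariance, the same bound holds for all sets of finite measure. The layer-cake formula then gives $L^{q,1}\subset Y$.

**The excluded cases.** Let $u_N=\min\{N,\log_+(1/|x|)\}$, so that $\|\nabla u_N\|_Q\le CN^{1/Q}$. Every primitive of $d_cu_N$ has supremum norm at least $N/2$. Thus the Lebesgue inequality fails for $(h,p)=(1,Q)$.

Next, let $\alpha$ be a top-degree form given by a smooth probability density supported where $u_N=N$. Every primitive $\phi$ satisfies
$$N=\int u_N\alpha\le CN^{1/Q}\|\phi\|_{Q/(Q-1)}.$$
Thus the inequality also fails for $(h,p)=(n,1)$.
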